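\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\newtheorem*{qds}{Quantitative Duffin--Schaeffer Theorem}
\newtheorem*{wids}{Weak Inhomogeneous Duffin--Schaeffer Theorem}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\title{Counting solutions in the inhomogeneous Duffin--Schaeffer problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative Duffin--Schaeffer theorem for every real inhomogeneous parameter $\gamma$. If $\psi:\mathbb N\to[0,1/2]$ is arbitrary and $\Psi(Q)=\sum_{q\le Q}\varphi(q)\psi(q)/q$ tends to infinity, then for almost every $x$ the inequality $\|qx-\gamma\|<\psi(q)$ has at least $(2-o(1))\Psi(Q)$ solutions $q\le Q$. The constant is optimal, and the bound becomes an asymptotic formula when the numerators are suitably restricted. The result comes from a variance estimate that is uniform in $\gamma$ and $\psi$. In particular we obtain a new proof of the weak inhomogeneous Duffin--Schaeffer conjecture, and extend it to linear forms.
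\end{abstract}

\maketitle

\section{Introduction and results}

Fix a real number $\gamma$, the \emph{inhomogeneous parameter}, and an \emph{approximating function} $\psi:\mathbb N\to[0,1/2]$. There are two things to ask about the inequality
\begin{equation}\label{main}
\|qx-\gamma\|<\psi(q)
\end{equation}
for a typical $x$: whether it has infinitely many solutions $q$, and how many it has up to $Q$. For monotonic $\psi$ both answers are classical. This paper concerns the second question when nothing is assumed about $\psi$ or $\gamma$. We write
\[
\mu(q)=\frac{\varphi(q)\psi(q)}{q},\qquad \Psi(Q)=\sum_{q\le Q}\mu(q).
\]

\subsection{Homogeneous theory}

Duffin and Schaeffer \cite{DS} showed that for $\gamma=0$ the divergence of $\sum\psi(q)$ does not guarantee infinitely many solutions. They conjectured that the divergence of $\sum\mu(q)$ does, even in reduced fractions. Koukoulopoulos and Maynard \cite{KM} proved this, and Aistleitner, Borda and Hauke then counted the solutions.

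\begin{qds}[\cite{ABH}]
If $\Psi(Q)\to\infty$, then for almost every $x$ the number of coprime pairs $(a,q)$ with $q\le Q$ and $|qx-a|<\psi(q)$ is asymptotic to $2\Psi(Q)$.
\end{qds}

The relative error was reduced to $\exp(-(\log\Psi)^{1/2-\eps})$ in \cite{HVW} and to $\Psi^{-1/2+\eps}$ in \cite{KMY}.

\subsection{Inhomogeneous theory}

Ram\'irez \cite{R} showed that the divergence of $\sum\psi(q)$ is insufficient for every $\gamma$, and proposed an inhomogeneous Duffin--Schaeffer conjecture with coprime numerators. That conjecture fails for all non-zero rational $\gamma$ and for a residual set of $\gamma$ \cite{HMP,HL}. Its weak form \cite{Yu,CT}, in which the numerators are unrestricted, was proved for rational $\gamma$ by Beresnevich, Hauke and Velani \cite{BHV}, and in general in a recent preprint of OpenAI.

\begin{wids}[\cite{OAI}]
If $\Psi(Q)\to\infty$, then for every $\gamma$ and almost every $x$ the inequality \eqref{main} has infinitely many solutions.
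\end{wids}

This statement gives no rate of growth for the number of solutions. Our main result is that every $\gamma$ has asymptotically at least as many as the reduced fractions supply for $\gamma=0$. Given sets $I_q\subset\ZZ/q\ZZ$, put
\[
\cN(x,Q)=\#\{(a,q): q\le Q,\ a\bmod q\in I_q,\ |qx-a-\gamma|<\psi(q)\}.
\]

\begin{theorem}\label{T1}
There is an absolute constant $c_1>0$ with the following property. For every real $\gamma$ and every approximating function with $\Psi(Q)\to\infty$, there are sets $I_q$ such that, for almost every $x$,
\[
\cN(x,Q)=2\Psi(Q)\Bigl(1+O\bigl(e^{-c_1\sqrt{\log\Psi(Q)}}\bigr)\Bigr)\qquad(Q\to\infty).
\]
In particular, \eqref{main} has at least $(2-o(1))\Psi(Q)$ solutions $q\le Q$ for almost every $x$.
\end{theorem}

\begin{remark*}
The constant $2$ is optimal for every $\gamma$: take $\psi$ supported on the primes and apply Fatou's Lemma. The sets $I_q$ depend on $\gamma$ and $\psi$. By \cite{HMP,HL}, they cannot in general be the reduced residues.
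\end{remark*}

Theorem \ref{T1} rests on a finite statement in which all constants are absolute.

\begin{theorem}\label{T2}
Let $\gamma$ be real and let $\psi$ be a finitely supported approximating function with $\Psi=\sum_q\mu(q)\ge2$. There are sets $I_q$ such that
\[
\int_0^1\bigl(\cN(x,\infty)-2\Psi\bigr)^2\,dx\ll\Psi^2e^{-c_0\sqrt{\log\Psi}},\qquad c_0>0.
\]
\end{theorem}

The uniformity in $\gamma$ and $\psi$ has consequences of its own.

\begin{corollary}\label{C3}
For every $\gamma$ and every approximating function with $\Psi=\sum_q\mu(q)<\infty$, the set of $x\in[0,1]$ for which \eqref{main} has a solution has measure $\gg\min(1,\Psi)$. If $\Psi\ge2$, its complement has measure $\ll e^{-c_0\sqrt{\log\Psi}}$.
\end{corollary}

\begin{corollary}\label{C4}
Let $\gamma$ be real and let $\psi:\ZZ^n\setminus\{0\}\to[0,1/2]$ be arbitrary. If the sum $\sum_{\mathbf q}\psi(\mathbf q)\varphi(\gcd\mathbf q)/\gcd\mathbf q$ diverges, then almost every $\mathbf x\in\mathbb R^n$ satisfies $\|\mathbf q\cdot\mathbf x-\gamma\|<\psi(\mathbf q)$ for infinitely many $\mathbf q$.
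\end{corollary}

To prove Theorem \ref{T2}, we first group the denominators around common multiples, using the concentration argument of \cite{KM} in the form given by Green and Walker \cite{GW}; compare \cite{HVW}. At each prime $p\mid q$ we then sieve the numerators by one residue class, determined by a rational approximation to $\gamma$. This device descends from the shift-reduced fractions of \cite{CT,BHV,AHR}. Common multiples, the divisor law in \eqref{law}, and rational models of the phase also appear in \cite{OAI}, where large common primes are handled by an inductive construction that suppresses nearby points. We use no result of \cite{OAI}.

Our main new tool is the \emph{softened} sieve of \S\ref{S4}, which leaves a small, adaptively chosen weight on the sieved class. It makes the correlations caused by large common primes summable. It also keeps every weight a product over primes, which is what allows an asymptotic formula.

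\section{Proofs of Theorem \ref{T1} and the corollaries: Reduction to finite sums}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
Let $C$ be a large constant and let $Q_k$ be least with $\Psi(Q_k)\ge\exp((C\log k)^2)$. Apply Theorem \ref{T2} to each block $(Q_{k-1},Q_k]$. The sum of $\mu$ over this block is $\Psi_k\asymp\Psi(Q_k)(\log k)/k$. By Chebyshev's inequality, the count for the block is $2\Psi_k(1+O(1/k))$ outside a set of measure $O(k^{-2})$. By the Borel--Cantelli Lemma, $\cN(x,Q_k)=2\Psi(Q_k)(1+O(1/k))$ for almost every $x$. Since $\cN$ is monotonic in $Q$, the theorem follows with $c_1=1/(2C)$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{C3}}]
We may assume finite support. The second assertion is Chebyshev's inequality. For the first, take $J$ large primes $\ell$ and define $\tilde\psi(\ell q)=\psi(q)$. With a suitable $J\ll1+1/\Psi$, the set belonging to $\tilde\psi$ has measure at least $1/2$. It is a union of $J$ sets, each of the same measure as the set belonging to $\psi$.
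\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{C4}}]
For primitive $\mathbf p$ let $\Psi_{\mathbf p}=\sum_{\ell\ge1}\psi(\ell\mathbf p)\varphi(\ell)/\ell$. If some $\Psi_{\mathbf p}$ is infinite, apply Theorem \ref{T1} to $\mathbf p\cdot\mathbf x$. Otherwise, the event that some $\ell\mathbf p$ is a solution has measure $\gg\min(1,\Psi_{\mathbf p})$, and these measures have divergent sum. Keep the larger event from each pair $\pm\mathbf p$. The events kept are pairwise independent, so almost every $\mathbf x$ lies in infinitely many.
\end{proof}

\section{Proof of Theorem \ref{T2}, first part: Hubs}

From now on $\psi$ has finite support and $q$ ranges over it. We may assume that $\Psi$ exceeds a large absolute constant. \emph{Mass} means measure with respect to $\mu$, or $\mu\times\mu$ for pairs. Objects attached to a second denominator $q'$ carry a prime, so that $\psi=\psi(q)$ and $\psi'=\psi(q')$. Put
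\[
h=\frac q{(q,q')},\qquad h'=\frac{q'}{(q,q')},\qquad D=D(q,q')=\max(\psi h',\psi'h).
\]
We write $r\sim R$ for $R/2<r\le R$, with $R$ a power of $2$, and $\tau(r;z)$ for the number of divisors of $r$ up to $z$. The \emph{$z$-smooth} and \emph{$z$-rough} parts of an integer are composed of its primes $\le z$ and $>z$. We fix $\kappa=10^{-6}$.

For positive integers $M,U$, the \emph{hub $(M,U)$ of size $S$} is the set of $q$ such that
\[
u\le U\quad\text{and}\quad v\psi(q)\le S/U,\qquad\text{where } u=\frac q{(q,M)},\quad v=\frac M{(q,M)}.
\]
Thus $q=Mu/v$ and $(u,v)=1$. Since $M/v$ divides $q$, we have
\begin{equation}\label{law}
\mu(q)\le S\cdot\frac1U\cdot\frac{\varphi(M/v)}M.
\end{equation}
The last two factors are probability distributions on $u\le U$ and $v\mid M$. Under each, divisibility by $d$ has probability at most $1/d$. In particular, a hub of size $S$ has mass at most $S$.

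We need the following case of \cite[Lemma 2.1]{GW}. Let $(a_i),(a'_j)$ be probability vectors on $\ZZ$, and let $(e_{ij})$ be a finitely supported probability vector on $\ZZ^2$. Suppose that $e_{ij}\le C\lambda^{|i-j|}(a_ia'_j)^{3/5}$, where $C\le1$ and $\lambda\le4/5$. Then $C\ge1/9$, and for some $k$ the sum of $e_{ij}$ over $|i-k|+|j-k|\ge2$ is $O(\lambda^3)$.

\begin{lemma}\label{hub}
Let $R\ge\Psi^{1/2}$, let $V,V'$ be sets of denominators, and let $E(V,V')$ be the mass of the pairs in $V\times V'$ with $D\le R$. Then $E(V,V')\ll\Psi^{6/5}R^{4/5}$. If $E(V,V')>\Psi^{6/5}/R$, then some hub of size $R^{40}$ meets $V'$ in mass at least $R^{-40}$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Put $Q=E(V,V')\Psi^{-6/5}$ and assume $Q>0$. We consider only primes that divide some denominator. Take non-empty $V_1\subset V$, $V_1'\subset V'$, and a set $P$ of primes such that each $p\in P$ has constant exponents $i_p$ on $V_1$ and $i'_p$ on $V_1'$. Put
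\[
B=\prod_{p\in P}p^{|i_p-i_p'|},\quad \Pi=\mu(V_1)\mu(V_1'),\quad E_1=E(V_1,V_1'),\quad Q_1=E_1\Pi^{-3/5}.
\]
Choose these data to maximize $10^{\#\{p\in P:\,p\le p_0\}}B^{7/20}Q_1$, where $p_0$ is a large constant. Then $Q\ll B^{7/20}Q_1$.

For $p\notin P$, split $V_1,V_1'$ by the exponent of $p$. By maximality the quoted lemma applies with $\lambda=p^{-7/20}$, and with $C=1/10$ if $p\le p_0$. So $p>p_0$. Since $\sum_{p>p_0}p^{-21/20}$ is small, there are $k_p\geq 0$ such that pairs carrying half of $E_1$ satisfy $|\ord_pq-k_p|+|\ord_pq'-k_p|\le1$ for all $p\notin P$. Call these pairs edges. Let $M,M'$ have exponents $i_p,i_p'$ on $P$ and $k_p$ elsewhere. On every edge $h=B_1uv'$ and $h'=B_2u'v$, for a fixed factorization $B=B_1B_2$.

Given an edge $(q_0,q_0')$, put $U=u(q_0)$ and $U'=u'(q_0')$. Let $V_2$ consist of the neighbors of $q_0'$ with $u\le U$, and define $V_2'$ symmetrically. Summing over $q_0$ first, we see that the edges with $\mu(V_2)<E_1/(8\mu(V_1'))$ have mass at most $E_1/8$. The same holds on the other side. Hence for some edge
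\[
\mu(V_2)\mu(V_2')\gg E_1^2/\Pi=Q_1^2\Pi^{1/5}\ge Q_1^{5/2},
\]
where we used $E_1\le\Pi$. The sets $V_2,V_2'$ lie in hubs of sizes $S=RU/(B_2U')$ and $S'=RU'/(B_1U)$. Therefore $Q_1^{5/2}\ll R^2/B$, and $Q\ll R^{4/5}B^{-1/20}$.

If $Q>1/R$, this gives $B\ll R^{36}$ and $Q_1^{5/2}\gg R^{-34}$. As $\Psi\le R^2$, both $\mu(V_2)$ and $\mu(V_2')$ are $\gg R^{-36}$. Finally, $S'\le R^2/\mu(V_2)\ll R^{38}$.
\end{proof}

Let $t$ run through the \emph{levels} $\Psi^{40},\Psi^{80},\Psi^{160},\dots$. At level $t$, as long as some hub of size $t$ contains unassigned denominators of mass at least $1/t$, assign them to that hub. Every $q$ is eventually assigned, and there are at most $t^2$ hubs of level $t$. Beyond the first level, every hub of size $t^{1/2}$ meets the denominators of level $t$ in mass less than $t^{-1/2}$. Apply Lemma \ref{hub} with $R=t^{1/80}$, using its first assertion at the first level and its second afterwards. We get
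\begin{equation}\label{middle}
\sum_{q'\text{ of level }t}\ \sum_{q:\,D\le t^{1/80}}\mu(q)\mu(q')\ll\Psi^2t^{-1/100}.
\end{equation}
Put $Y(X)=\exp((\log X)^5)$ and $Z(X)=\exp((\log X)^8)$.

\begin{lemma}\label{prune}
After discarding mass $O(1)$, every $q$ in a hub $(M,U)$ of level $t$ satisfies the following.
\begin{enumerate}
\item[(a)] $u\ge U/t^4$ and $v\psi\ge1/(t^3U)$.
\item[(b)] The $Y(t)$-rough part of $v$ is square-free.
\item[(c)] For all $X\ge t$, the $Y(X)$-smooth parts of $u$ and $v$ are at most $Z(X)$.
\item[(d)] $\tau(u;Z(t)^{101})\le t^\kappa$ and $\tau(v;Z(t)^{101})\le t^\kappa$.
\item[(e)] For all $z\ge t$, at most $(\log z)^2$ primes $p\le z$ divide $uv$.
\item[(f)] For every hub $(\bar M,\bar U)$ of level at most $t^{1/1000}$, on writing $q=\bar M\bar u/\bar v$ with $(\bar u,\bar v)=1$, we have $\max(\bar u/\bar U,\,\bar U\bar v\psi)>t^{1/5}$.
\end{enumerate}
\end{lemma}

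\begin{proof}[\textbf{Proof}]
By \eqref{law}, an event of probability $O(t^{-4})$ in each hub costs mass $O(1/t)$ at level $t$. This covers (b) and the first half of (a). It covers (c), (d), (e) by Markov's inequality, because of these three estimates:
\begin{itemize}
\item the $(1/\log z)$-th power of the $z$-smooth part has mean $O(1)$;
\item $\tau(\cdot\,;z)^k$ has mean $O_k((\log z)^{2^k})$;
\item $2^{\#\{p\le z:\,p\mid uv\}}$ has mean $O((\log z)^2)$.
\end{itemize}
For (c) and (e) it suffices to test $X,z\in\{t,t^2,t^4,\dots\}$, with thresholds $\exp((\log X)^7)$ and $(\log z)^2/4$. The failures of the second half of (a) lie in $t^2$ hubs of size $t^{-3}$. The failures of (f) lie in $O(t^{1/500})$ hubs $(\bar M,\lfloor t^{1/5}\bar U\rfloor)$ of size $t^{1/2}$, and each of these costs at most $t^{-1/2}$.
\end{proof}

\section{Proof of Theorem \ref{T2}, second part: Softened sieves}\label{S4}

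Let $\cP$ be a finite set of odd primes. In this section all primes lie in $\cP$, and $m=p_1p_2\cdots$, with $p_1<p_2<\cdots$, is a square-free product of them. Let $\nu$ be the probability measure under which the events $p\mid m$ are independent, with probabilities $1/p$.

A \emph{rule} assigns to each $m$ numbers $\eta_0,\dots,\eta_{\omega(m)}\in[0,1/2]$, where $\eta_i$ depends only on $p_1,\dots,p_i$. With $p_0=0$ and $p_{\omega(m)+1}=\infty$, put
\begin{equation}\label{eps}
\eps_p=\eta_i\prod_{p_i<\ell<p}\Bigl(1-\frac1\ell\Bigr)\quad(p_i<p\le p_{i+1}),\qquad H_i=\sum_{k<i}\eta_k,\qquad G_p=\sum_{\ell<p}\frac{\eps_\ell}\ell .
\end{equation}
Call $m$ \emph{$\beta$-balanced} if $\sum\eta_i^2\le\beta$ and $|\sum_{p\in I}\eps_p(\one_{p\mid m}-1/p)|\le\beta$ for every interval $I$. Here $\beta\ge1$. Since $\eta_i=\eps_{p_{i+1}}+\sum_{p_i<p<p_{i+1}}\eps_p/p$, a balanced $m$ has $H_i\le2G_{p_i}+O(\beta)$. Consequently,
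\begin{equation}\label{gain}
\prod_{\ell<p,\ \ell\nmid m}\Bigl(1-\frac{\eps_\ell}\ell\Bigr)\le e^{O(\beta)}e^{-G_p}\le e^{O(\beta)}e^{-H_i/2}\qquad(p\ge p_i).
\end{equation}
For $A\ge1$, call a set $\cV$ \emph{$(\beta,A)$-good} if every $m\in\cV$ is $\beta$-balanced and satisfies
\[
\sum_{i\ge1}e^{-H_i/2}\,\nu(\cV\mid p_1,\dots,p_i)\le A .
\]

\begin{lemma}\label{rule}
Let $\cV$ be any set, $0<\sigma\le1/4$, and $L\ge32$. Define a rule by $\eta_0=0$ and
\[
\eta_i=\frac8{L+i}+\zeta_i,\qquad\zeta_i=\sigma\,\one_{i\le L^2}\,e^{-H_i/4}\,\nu(\cV\mid p_1,\dots,p_i).
\]
After removing a set of measure $O(\sigma\nu(\cV)+e^{-L/128})$, the set $\cV$ is $(O(1),O(1/\sigma))$-good.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Comparison with an integral gives $\sum\eta_ie^{-H_i/4}\ll1$. Hence $\sum\eta_i^2\ll1$, and the terms $i\le L^2$ in the definition of goodness total $O(1/\sigma)$. The other terms total $O(1)$, because $e^{-H_i/2}\le((L+1)/(L+i))^4$.

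The sum of $\eps_p(\one_{p\mid m}-1/p)$ over $p_i<p\le p_{i+1}$ equals $\eta_i\xi_i$, where $|\xi_i|\le1$ and $\xi_i$ has mean zero given $p_1,\dots,p_i$. A part of such a range contributes $O(1)$. By Azuma's maximal inequality, the partial sums of $8\xi_i/(L+i)$ stay in $[-1,1]$ outside a set of measure $2e^{-L/128}$. By Doob's inequality, the partial sums of $\zeta_i\xi_i$ do so outside a set of measure at most
\[
\EE\sum\zeta_i^2=\sigma\,\EE\Bigl[\one_\cV\sum\zeta_ie^{-H_i/4}\Bigr]\ll\sigma\nu(\cV).\qedhere
\]
\end{proof}

\begin{remark*}
If we fix the prime factors of $m$ up to some point, say $i_0$ of them, this rule \emph{restricts} to a rule on the remaining primes. It has $\eta_i\ge8/(L+i_0+i)$ for $i\ge1$, with equality for $i>L^2$. So any set of tails of retained integers is $(O(1),O(L+i_0))$-good.
\end{remark*}

Let $x_p\in\{0,1\}$ be independent variables of mean $1/p$. Put
\[
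f_p(m,x)=\begin{cases}x_p&\text{if }p\mid m,\\ 1-\eps_p/p-(1-\eps_p)x_p&\text{if }p\nmid m.\end{cases}
\]
The mean $\nu_p(m)$ of $f_p$ is $1/p$ or $1-1/p$, respectively. Given two rules and a number $e$, define
\[
K_e(m,m')=\prod_{p\le e}\EE\bigl[f_p(m,x)f'_p(m',x)\bigr]\prod_{p>e}\nu_p(m)\nu_p(m').
\]
The factor at $p\le e$ is
\begin{equation}\label{local}
\frac1p,\qquad\frac{\eps_p}p\Bigl(1-\frac1p\Bigr),\qquad\Bigl(1-\frac1p\Bigr)\Bigl(1-\frac{\eps_p+\eps_p'-\eps_p\eps_p'}p\Bigr),
\end{equation}
according as $p$ divides both of $m,m'$, only $m'$, or neither. The remaining case is symmetric.

Suppose we are also given \emph{cut functions} $e(m,p)\ge p$ and $e'(m',p)\ge p$. Let $e_0$ be the largest common prime factor of $m,m'$ below which they have the same prime factors, or $0$ if there is none. Let $p$ be the least prime dividing exactly one of them. Define
\[
K(m,m')=K_{e_0}(m,m')+K_{e(m,p)}(m,m')+K_{e'(m',p)}(m,m'),
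\]
omitting the last two terms if $m=m'$.

\begin{lemma}\label{kernel}
If $\cV,\cV'$ are $(\beta,A)$-good for their respective rules, and $0<\theta<1$, then
\[
\sum_{m\in\cV}\sum_{m'\in\cV'}K(m,m')\ll_\theta Ae^{O(\beta)}\nu(\cV)^\theta\nu(\cV')^{1-\theta}.
\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
We suppress factors $e^{O(\beta)}$. The terms $K_{e_0}$ with $e_0=0$ total at most $\nu(\cV)\nu(\cV')$. By \eqref{gain} and \eqref{local}, the other terms $K_{e_0}$ total
\[
\ll\sum_{m\in\cV}\nu(m)\sum_{i\ge1}e^{-H_i'/2}\nu(\cV'\mid p_1,\dots,p_i)\le A\nu(\cV).
\]
The last step holds because the non-zero terms of the inner sum all come from initial segments of a single member of $\cV'$. By symmetry this part is $\ll A\min(\nu(\cV),\nu(\cV'))$.

For the remaining terms, fix $p$ and the common part $z$ of $m,m'$ below $p$. By symmetry suppose that $p\mid m'$. Put $a=\nu(\cV\mid z,\,p\nmid m)$ and $a'=\nu(\cV'\mid z,\,p\mid m')$. Let $F(x)$ be the sum of $\prod_{\ell>p}f_\ell(m,x)$ over the $m\in\cV$ with these data, and define $F'$ likewise. Then $\EE F=a$ and $\EE F'=a'$.

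We claim that $F,F'\ll1$. Put $y_\ell=(1-\eps_\ell/\ell)(1-\eps_\ell)^{-\one_{\ell\mid m}}$. For either value of $x_\ell$, the values of $f_\ell/y_\ell$ in the cases $\ell\mid m$ and $\ell\nmid m$ add up to $1$. As $\eps_\ell$ depends only on smaller primes, the sum of $\prod_{\ell>p}f_\ell/y_\ell$ over all tails is $1$. For balanced $m$ we have $\prod_{\ell>p}y_\ell\ll1$, which proves the claim.

Write $F'_e=\EE[F'\mid x_\ell,\ \ell\le e]$. In the sum of $K_{e(m,p)}$, the primes above $p$ contribute
\[
\sum_m\EE\Bigl[F'_{e(m,p)}\prod_{\ell>p}f_\ell(m,x)\Bigr]\le\EE\bigl[F\sup_eF'_e\bigr]\ll_\theta a^\theta a'^{\,1-\theta},
\]
by the inequalities of H\"older and Doob. The same holds for $K_{e'(m',p)}$. The primes up to $p$ contribute
\[
\ll\omega(p,z):=\one_{a>0}\,e^{-G_p}\,\frac{\eps_p}p\prod_{\ell<p}\nu_\ell(z).
\]
Now $\sum\omega a\ll\nu(\cV)$, since $\sum_pe^{-G_p}\eps_p/p\ll1$ along every $m$. Also $\sum\omega a'\ll\nu(\cV')$, since along every $m'$ the bound \eqref{gain} gives
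\[
\sum_{p\mid m',\ a>0}e^{-G_p}\eps_p\ll\sum_i\eta_ie^{-H_i/2}\ll1 .
\]
H\"older's inequality in $(p,z)$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{T2}, third part: The second moment}

\subsection{The weights}

Let $q$ lie in a hub $(M,U)$ of level $t$. Let $n$ be the $Y(t)$-rough part of $v$, let $\cP$ be the set of primes $p>Y(t)$ dividing $M$, and put $\pi=\prod_{p\mid q,\,p\le Y(t)}(1-1/p)$. By Lemma \ref{prune}(e),
\[
\tilde\mu(q):=n\psi\,\pi\,\nu(n)=(1+O(1/t))\,\mu(q).
\]
Group the hubs of level $t$ into \emph{classes} according to the $Y(t)$-rough part of $M$. Within a class, let $\Phi(n)$ be the sum of $n\psi\pi$ over the $q$ with a given $n$. By Lemma \ref{prune}(c), $\Phi(n)\le t^4$.

Discard the $q$ with $\Phi(n)<t^{-4}$, and split the remaining $n$ into $O(\log t)$ sets $\cV_i=\{n:\Phi(n)\sim2^i\}$. Give each $\cV_i$ the rule of Lemma \ref{rule}, with $\sigma=\Psi^{-1/2}$ and $L=(\log t)^2$, and discard the exceptional $n$. The total mass discarded so far is $O(\Psi^{1/2})$. Each remaining $q$ now has numbers $\eps_p$ for $p\in\cP$. Put $\eps_p=0$ for $p\le Y(t)$.

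Next we attach to $q$ some rational numbers $\alpha$, called \emph{anchors}. Below, $b$ denotes a positive integer. An anchor need not exist, but in each case the spacing of the eligible rationals shows that there is at most one. Put $T=t^{1/1000}$.
\begin{itemize}
\item \emph{Small primes.} Let $n^*$ be $n$ divided by its least prime factor if $n>1$ and $n\psi>T^{-5}$, and let $n^*=n$ otherwise. The anchor at all $p\le Y(t)$ satisfies $n^*|\gamma-\alpha|\le T^{-3}$ and $bn^*\alpha\in\ZZ$ for some $b\le T$.
\item \emph{Large primes.} For $p\in\cP$ with $p\nmid n$, let $p^+$ be the least prime factor of $n$ above $p$. The anchor at $p$ satisfies $|\gamma-\alpha|\le p^{1/10}\psi$ and $bn\alpha\in p^+\ZZ$ for some $b\le p^{1/10}$. If there is no $p^+$, there is no anchor.
\item \emph{The $u$-anchor.} This is defined when $U>Y(t)$. It satisfies $v|\gamma-\alpha|\le U^{-3/4}$ and $bv\alpha\in\ZZ$ for some $b\le U^{1/4}$.
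\end{itemize}
Consider the primes $p\mid q$ with $p\le Y(t)$, and the primes $p\in\cP$ with $p\nmid n$. If the anchor $\alpha$ at such a prime exists and is $p$-integral, put
\[
w_p(a)=1-\frac{\eps_p}p-(1-\eps_p)\one_{a+\alpha\equiv0\ (\mathrm{mod}\ p)} .
\]
If not, put $w_p=1-1/p$. At all other primes put $w_p=1$. Let $\chi(a)=0$ if the $u$-anchor $\alpha$ exists and $\ord_p(a+\alpha)>0$ for some prime $p>Y(t)$ dividing $u$, and let $\chi(a)=1$ otherwise. Finally, define
\[
F_q(x)=\sum_{a\in\ZZ}\chi(a)\prod_pw_p(a)\,\one_{|qx-a-\gamma|<\psi}.
\]
The weights lie in $[0,1]$ and have period $q$. By Lemma \ref{prune}(e), $\int_0^1F_q=2\mu(q)(1+O(1/t))$.

\subsection{Overlaps}

The intervals of $(a,q)$ and $(a',q')$ can meet only if $j=h'a-ha'$ satisfies
\begin{equation}\label{res}
|j+h'\gamma-h\gamma|\le2D .
\end{equation}
We consider only such $j$. Each has $(q,q')$ solutions $(a,a')$ per period, and they differ by multiples of $(h,h')$. Let $W_p(j)$ be the mean of $w_p(a)w_p'(a')$ over these solutions. Let $S_p(j)$ be $W_p(j)$ divided by the means of $w_p$ and $w'_p$. Dropping $\chi,\chi'$ and using the Chinese Remainder Theorem, we get
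\begin{equation}\label{overlap}
\int_0^1F_qF_{q'}\le4\psi\psi'\sum_j\Delta(j)\prod_pW_p(j)=4\tilde\mu(q)\tilde\mu(q')\sum_j\Delta(j)\prod_pS_p(j).
\end{equation}
Here $\Delta$, the normalized length of the overlap, is a unimodal probability density on $\mathbb R$ bounded by $1/(2D)$.

If $p\mid h$, then $j$ determines $a$ modulo $p$, and $S_p$ is $w_p(a)$ divided by its mean. The case $p\mid h'$ is symmetric. If $p\nmid hh'$, then $S_p=1$ unless both weights are non-constant, in which case
\begin{equation}\label{sync}
S_p(j)=1+\frac{(1-\eps_p)(1-\eps'_p)}{(p-1)^2}\Bigl(p\,\one_{j+h'\alpha-h\alpha'\equiv0\ (\mathrm{mod}\ p)}-1\Bigr).
\end{equation}
We call $p$ \emph{aligned} if the congruence in \eqref{sync} holds. In all cases $0\le S_p\le(1-1/p)^{-1}$.

Let $q,q'$ lie in hubs $(M,U),(M',U')$ of levels $s\le t$, and keep $T=t^{1/1000}$. Put
\[
N=\frac M{(M,M')},\quad N'=\frac{M'}{(M,M')},\quad\Xi=\max\Bigl(\frac{NU}{U'},\frac{N'U'}U\Bigr),\quad X=\max(t,\Xi^{1/100}),
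\]
and $Y=Y(X)$, $Z=Z(X)$. Since $NN'\le\Xi^2<Y$, the numbers $M,M'$ have the same $Y$-rough part. Write $v=v_0m$, where $m$ is the $Y$-rough part, so that $v_0\le Z$. Put
\[
c=(m,m'),\qquad g=(u,u'),\qquad g_0=(v_0,v_0'),\qquad k=(Nuv_0',N'u'v_0).
\]
Then
\begin{gather}
h=\frac{h_0m'}c,\quad h'=\frac{h_0'm}c,\qquad\text{where}\quad h_0=\frac{Nuv_0'}k,\quad h_0'=\frac{N'u'v_0}k,\notag\\
k=gg_0\Bigl(N,\frac{u'v_0}{gg_0}\Bigr)\Bigl(N',\frac{uv_0'}{gg_0}\Bigr)\in[g,gZ^2].\label{k}
\end{gather}
By Lemma \ref{prune}(a),
\begin{equation}\label{Dsize}
\frac{\Xi}{t^7kc}\le D\le\frac{t\Xi}{kc}\le X^{208}\min(\psi h',\psi'h).
\end{equation}
In particular, $D<Y^{-1/2}$ if $c>1$. Put
\begin{equation}\label{varpi}
\rho=m\psi\le\frac s{Uv_0},\qquad \rho'=m'\psi'\le\frac t{U'v_0'},\qquad\varpi=\frac{\rho\rho'}{cD}\le\frac{t\Xi}{kh_0h_0'}.
\end{equation}
For $E\ge Y$ let $m_E$ be the $E$-rough part of $m$, and let $\Omega_E(j)=[m_E,m'_E]^{-1}\prod_{p>E}W_p(j)$. Then \eqref{overlap} gives
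\begin{equation}\label{crude}
\int_0^1F_qF_{q'}\ll\varpi\sum_j\Omega_Y(j)\prod_{p\le Y}W_p(j).
\end{equation}

From now on we ignore pairs with $\int F_qF_{q'}=0$. So if $D<1/4$, there is exactly one $j$, and it comes from numerators $a,a'$ of non-zero weight. We call a pair of rationals $(\alpha,\alpha')$ \emph{exact} if $j+h'\alpha-h\alpha'=0$. This says that $(a+\alpha)/q=(a'+\alpha')/q'$, and it has two consequences.
\begin{enumerate}
\item[(E1)] If $p\mid h$ and $\alpha,\alpha'$ are $p$-integral, then $a+\alpha\equiv0\pmod p$. The same holds with $q,q'$ interchanged.
\item[(E2)] If $D<1/4$, $\alpha$ is the $u$-anchor of $q$, and $bv'\alpha'\in\ZZ$, then $\ord_pu\le\ord_p(bu')$ for all $p>Y$.
\end{enumerate}
For (E2), let $p\mid u$. Since $\chi(a)\ne0$, the number $(a+\alpha)/q$ has order at most $-\ord_p(Mu)$ at $p$, while its denominator divides $bM'u'$.

Call the pair $(q,q')$ \emph{tame} if $\min(g,U/g)\le Z^{100}$. Suppose that $c>1$, and that a prime $p$ divides exactly one of $m,m'$ and is less than the largest prime factor of $c$. Call $p$ \emph{regular} if there are an exact pair $(\alpha,\alpha')$ and $b\le p^{1/10}$ with
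\[
|\gamma-\alpha|\le p^{1/10}\psi,\quad|\gamma-\alpha'|\le p^{1/10}\psi',\quad bm\alpha\in(m,cp)\ZZ,\quad bm'\alpha'\in(m',cp)\ZZ,
\]
and \emph{irregular} otherwise. A pair $(q,q')$ is \emph{regular} if it has no irregular prime. This includes all pairs with $c=1$.

\subsection{Conclusion of the proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Split the levels into ten families according to their index modulo $10$. Within a family, $s<t$ implies $s\le t^{1/1000}$. Let $F$ be the sum of $F_q$ over one family, and let $\Psi_*$ be its mass. Then $\int F=2\Psi_*+O(1)$. We bound $\int F^2$ using the claims proved in \S\ref{S6}.

By Claim \ref{far}, the pairs with $D>X^{1/80}$ contribute at most $4\Psi_*^2+O(\Psi^2e^{-c_0\sqrt{\log\Psi}})$. For each level $t$, the pairs with $X=t$ and $T^{-5}<D\le t^{1/80}$ contribute $\ll\Psi^2t^{-1/100}T^5\log Y$, by \eqref{overlap}, Claim \ref{top} and \eqref{middle}.

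Call all other pairs \emph{close}. The close pairs that are irregular or not tame contribute $O(X^{-10})$ for each pair of hubs, by Claims \ref{wild} and \ref{irreg}, and there are $O(t^4)$ pairs of hubs with larger level $t$. The tame regular close pairs contribute $O(\Psi^{3/2})$, by Claims \ref{apart} and \ref{same}. Therefore
\[
\int_0^1(F-2\Psi_*)^2\ll\Psi^2e^{-c_0\sqrt{\log\Psi}}.
\]
Adding the ten families gives the same bound for $\int(\sum_qF_q-2\Psi)^2$.

Now place each residue $a\bmod q$ in $I_q$ independently, with probability equal to its weight, and let $I_q$ be empty for discarded $q$. The expected value of $\int(\cN-\sum_qF_q)^2$ is at most $\sum_q\int F_q\ll\Psi$. So some choice of the sets $I_q$ satisfies the theorem.
\end{proof}

\section{Proofs of the claims}\label{S6}

We begin with two lemmas.

\begin{lemma}\label{lattice}
Let $d,d'$ be positive integers, $0<\delta\le1$ and $D^*\le\delta/100$. Let $\cR$ be a set of at least $\max(2,\delta RR')$ integer triples $(r,r',j)$ with
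\[
1\le r\le R,\quad1\le r'\le R',\quad(r,r')=1,\quad|j+r'd\gamma-rd'\gamma|\le D^*.
\]
Then there are a positive integer $b\ll1/\delta$ and rationals $\alpha,\alpha'$ such that $bd\alpha,\,bd'\alpha'\in\ZZ$, such that $j+r'd\alpha-rd'\alpha'=0$ on $\cR$, and such that
\[
|\gamma-\alpha|\ll\frac{D^*}{\delta R'd},\qquad|\gamma-\alpha'|\ll\frac{D^*}{\delta Rd'}.
\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
By triangulation, a finite subset of $\ZZ^n$ whose convex hull has volume $V>0$ has at most $(n+1)!\,V$ points. The hull of $\cR\cup\{0\}$ has volume at most $2D^*RR'$, so it must lie in a plane. Distinct triples have non-proportional $(r,r')$. Hence the plane has the form $bj+b_1r'-b_2r=0$, with $b\ge1$ and $\gcd(b,b_1,b_2)=1$.

The points $(r,r')$ lie in a lattice of index $b$. Together with $0$ they therefore have a hull of area at least $b|\cR|/6$, and so $b\le6/\delta$. This area is at most four times the largest determinant of two of the points, so that determinant is $\gg\delta RR'$. Put $\alpha=b_1/(bd)$ and $\alpha'=b_2/(bd')$. At those two points, apply Cramer's rule to $|r'd(\gamma-\alpha)-rd'(\gamma-\alpha')|\le D^*$.
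\end{proof}

\begin{lemma}\label{hyper}
Let $x,x',y$ be finitely supported non-negative functions on $\mathbb Q_{>0}$. Suppose that $x'$ is supported on at most $t^{500}$ points, and $y$ on fractions with numerator and denominator at most $t^{200}$. Then
\[
\sum_{\lambda,\lambda'}x(\lambda)x'(\lambda')y(\lambda/\lambda')\ll t^\kappa\|x\|_2\|x'\|_2\|y\|_2 .
\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
Take Fourier transforms on the torus with one coordinate for each prime. The sum is at most $\|\hat x\|_2\|\hat x'\|_{2k/(k-1)}\|\hat y\|_{2k}$. Interpolating between $L^2$ and $L^\infty$ bounds the middle factor by $t^{250/k}\|x'\|_2$.

Weissler's inequality \cite{W} says that the Fourier multiplier $(2k-1)^{-|n|/2}$ is a contraction from $L^2$ to $L^{2k}$ of the circle. By Minkowski's inequality the same is true of its tensor powers. Split $y$ into $O((\log t)^{p_0})$ pieces according to the exponents of the primes up to a constant $p_0$. Up to a character, each piece has total degree at most $400\log t/\log p_0$. Hence
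\[
\|\hat y\|_{2k}\ll(\log t)^{p_0}(2k)^{200\log t/\log p_0}\|y\|_2 .
\]
Take $k$ large, and then $p_0$ large.
\end{proof}

\begin{claim}\label{top}
If $E\ge Y$ and $c$ has no prime factor above $E$, then $\prod_{p>E}S_p(j)\le1+O(1/X)$.
\end{claim}

\begin{proof}[\textbf{Proof}]
By Lemma \ref{prune}(e), the product of $(1-1/p)^{-1}$ over the primes $p>E$ dividing $hh'$ is $1+O(1/X)$. Any other prime with $S_p>1$ is aligned.

Let $p>E$ be aligned, with anchors $\alpha,\alpha'$ and associated integers $b,b'$. Then $kcbb'(j+h'\alpha-h\alpha')$ is an integer divisible by $p$. By \eqref{res} and \eqref{Dsize} its size is at most $4p^{3/10}t\Xi<p$. So $(\alpha,\alpha')$ is exact.

Let $p^*$ be the least prime factor of $mm'$ above $p$, which exists because the anchors do. Say $p^*\mid m'$, so that $p^*\nmid m$. Then $\alpha$ is also the anchor of $q$ at $p^*$, and $\alpha'$ is $p^*$-integral. By (E1), $S_{p^*}=\eps_{p^*}$. By \eqref{eps}, this factor cancels the factors $(1-1/p)^{-1}$ of all the aligned primes that have the same $p^*$.
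\end{proof}

\begin{claim}\label{far}
If $D>X^{1/80}$, then $\int F_qF_{q'}\le4\mu(q)\mu(q')\bigl(1+O(e^{-c_0\sqrt{\log X}})\bigr)$.
\end{claim}

\begin{proof}[\textbf{Proof}]
Here $c=1$, so Claim \ref{top} handles the primes above $Y$ in \eqref{overlap}. The sum of $\Delta(j)$ over a residue class modulo $d$ is $1/d+O(1/D)$. Put $z=\exp\sqrt{\log X}$.

Only $(\log X)^{O(1)}$ primes in $(z,Y]$ divide $hh'$, and they contribute a factor at most $1+O(z^{-1/2})$. The other primes in $(z,Y]$ contribute at most $1+O(\log Y\sum_{\text{aligned}}1/p)$. The effect of this error on the sum over $j$ is
\[
\ll(\log Y)^2\sum_{z<p\le Y}\frac1p\Bigl(\frac1p+\frac1D\Bigr)\ll z^{-1/2}.
\]

For $p\le z$ write $S_p=1+y_p$. Then $y_p(j)=B_p(\one_{j\equiv j_p\,(p)}-1/p)$ for some $j_p$ and some $|B_p|\le2$. For square-free $z$-smooth $d$ put $y_d=\prod_{p\mid d}y_p$, and let $J=\lfloor\sqrt{\log X}/1000\rfloor$. Grouping terms by their $J$ smallest primes gives
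\[
\Bigl|\prod_{p\le z}S_p-\sum_{\omega(d)<J}y_d\Bigr|\ll\log z\sum_{\omega(d)=J}|y_d|.
\]
Each $y_d$ with $d>1$ has mean zero, and $|y_p|$ has mean at most $4/p$. So the sum of $\Delta(j)\prod_{p\le z}S_p(j)$ differs from $1$ by
\[
\ll\log z\,\biggl(\frac{(4\sum_{p\le z}1/p)^J}{J!}+\frac{(2z^2)^J}D\biggr)\ll e^{-J}.\qedhere
\]
\end{proof}

We now specify the cut function, which is the same for $q$ and $q'$. Given $m$ and $p$, let $\ell$ be the least prime factor of $m$ with $\ell\ge p$. There is at most one rational $\alpha$ with $m|\gamma-\alpha|\le p^{1/4}$ and $bm\alpha\in\ell\ZZ$ for some $b\le p^{1/4}$. If it exists, let $e(m,p)$ be the largest prime $e\mid m$ such that every prime factor of $m$ in $[p,e]$ divides the numerator of $m\alpha$. If $\ell$ or $\alpha$ does not exist, let $e(m,p)=p$.

\begin{claim}\label{reg}
If $E\ge Y$ and no irregular prime exceeds $E$, then $\Omega_E(j)\ll K(m_E,m'_E)$. Here $K$ is formed from the rules of $q,q'$ restricted to the primes above $E$, and from the cuts $e(m,\cdot)$ and $e(m',\cdot)$. The claim remains true if one prime factor $p_0\le E^{1/10}$ is deleted from $m$ or $m'$ in computing the cuts.
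\end{claim}

\begin{proof}[\textbf{Proof}]
First suppose that no prime above $E$ and below the largest prime factor of $c$ divides exactly one of $m,m'$. Then take $e=e_0$, computed for $m_E,m_E'$.

Otherwise let $p$ be the least such prime. It is regular; let $\alpha,\alpha',b$ be its data. Any larger regular prime $\tilde p$ has the same $\alpha,\alpha'$, because $m\alpha-m\tilde\alpha$ is a multiple of $c/(b\tilde b)$ of size at most $2\tilde p^{1/10}t$, and $c>\tilde p$. It follows that $\alpha,\alpha'$ are the rationals defining $e(m,p)$ and $e(m',p)$, and that both cuts are at least the largest prime factor of $c$. Deleting $p_0$ replaces $b$ by $bp_0\le p^{1/5}$ and leaves the cuts unchanged. Let $e$ be the smaller cut.

If a prime $\tilde p\in[p,e]$ divides only $m'$, then the next prime factor of $m$ is at most $e(m,p)$. So $\alpha$ is the anchor of $q$ at $\tilde p$. Also $\alpha'$ is $\tilde p$-integral, and (E1) gives $W_{\tilde p}=\eps_{\tilde p}(1-1/\tilde p)$. Primes dividing only $m$ are symmetric.

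In both cases, the factors of $\Omega_E$ at the primes of $mm'$ in $(E,e]$ are those in \eqref{local}. By \eqref{sync}, the factor at any other prime of $\cP$ in $(E,e]$ is at most that in \eqref{local}, apart from a factor $1+O(1/p)$ when $p\mid uu'$. These extra factors have bounded product. The primes above $\max(e,E)$ are covered by Claim \ref{top}. Hence $\Omega_E\ll K_e$.
\end{proof}

For $E=Y$, this kernel depends on the hubs and on $v,v'$, but not on $u,u'$. Fix the hubs and $v_0,v_0'$, and let $\cV'$ be any set of values of $m'$ that occur. Separate the $O(\log t)$ possible rules on each side. Lemma \ref{kernel}, the remark after Lemma \ref{rule}, and Lemma \ref{prune}(e) then give
\begin{equation}\label{Ksum}
\sum_m\sum_{m'\in\cV'}K(m,m')\ll(\log X)^{O(1)}\nu(\cV')^{1-\kappa}.
\end{equation}

\begin{claim}\label{wild}
Fix two hubs, $m$, $m'$, and $\Gamma\ge Z^{100}$. The sum of $\varpi$ over the pairs with $\min(g,U/g)>\Gamma$ is $O(\Gamma^{-1/20})$. Consequently, the regular pairs from two given hubs that are not tame contribute $O(X^{-10})$.
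\end{claim}

\begin{proof}[\textbf{Proof}]
It suffices to treat $\min(g,U/g)\in(\Gamma,2\Gamma]$. Fix $v_0,v_0'$ and the ranges $k\sim K_0$, $h_0\sim R$, $h_0'\sim R'$. There are $O(Z^3)$ choices. Let $\cR$ be the set of triples $(h_0,h_0',j)$ that occur, and put
\[
d=m/c,\qquad d'=m'/c,\qquad D^*=4t\Xi/(K_0c),\qquad\delta=\Gamma^{-1/10}.
\]
Note that $R\ge\Gamma/Z^3$, so $\delta RR'\ge2$.

Suppose that $|\cR|\ge\delta RR'$. Lemma \ref{lattice} and \eqref{Dsize} give an exact pair with $b\ll1/\delta$ and $|\gamma-\alpha|\ll X^{208}\psi/\delta$. As $U\ge\Gamma^2$, this $\alpha$ is the $u$-anchor of $q$. By (E2) and Lemma \ref{prune}(c), $u/g\le bZ$. This contradicts $u/g\ge\Gamma/t^4$.

So $|\cR|<\delta RR'$. Each triple comes from at most $K_0$ pairs, so by \eqref{varpi} the sum is $\ll Z^3t\Xi\delta\ll\Gamma^{-1/20}$. For the last assertion take $\Gamma=Z^{100}$, and use \eqref{crude}, Claim \ref{reg} and \eqref{Ksum} for each of the at most $Z^2$ values of $(v_0,v_0')$.
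\end{proof}

\begin{claim}\label{irreg}
The irregular pairs from two given hubs contribute $O(X^{-10})$.
\end{claim}

\begin{proof}[\textbf{Proof}]
Let $p_0\sim P$ be the largest irregular prime. Say that $m'=p_0\hat m$; the other case is symmetric. We first show that, for fixed $P$, $m$ and $\hat m$,
\begin{equation}\label{sparse}
\sum\varpi/p_0\ll X^{101}(\log P)^{O(1)}P^{-1/40}.
\end{equation}
By Claim \ref{wild} we may assume that $\min(g,U/g)\le PZ^{100}$. There are then $(\log P)^{O(1)}$ choices of ranges $k\sim K_0$, $h_0p_0\sim R$, $h_0'\sim R'$. Fix one, and let $\cR$ be the set of triples $(r,r',j)=(h_0p_0,h_0',j)$ that occur. Put
\[
d=m/c,\qquad d'=\hat m/c,\qquad D^*=4t\Xi/(K_0c),\qquad\delta=P^{-1/20}.
\]
We have $D^*\le\delta/100$, because $c>p_0>Y$. If $|\cR|\ge\delta RR'$, then Lemma \ref{lattice} and \eqref{Dsize} would show that $p_0$ is regular. So $|\cR|<\delta RR'$.

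Given $(r,r')$ and $k$, the pair $(q,q')$ is determined by the divisors $p_0\mid r$, $v_0'\mid kr$ and $v_0\mid kr'$, all of which are at most $PZ$. By the Cauchy--Schwarz inequality and the moment bound for $\tau(\cdot\,;PZ)$, there are $\ll\delta^{1/2}K_0RR'(\log P)^{O(1)}$ pairs. Each has $\varpi/p_0\ll t\Xi/(K_0RR')$. This proves \eqref{sparse}.

Put $E=P^{10}$. By Claim \ref{reg},
\[
\Omega_Y(j)\ll\frac{K(m_E,\hat m_E)}{p_0\,[m/m_E,\hat m/\hat m_E]},
\]
with cuts $e(m,\cdot)$ and $e(\hat m,\cdot)$. The two restricted rules still depend on $p_0,v_0,v_0'$, and we must remove this dependence before using \eqref{sparse}.

In each restricted rule, raise $\eta_i$ to $1/2$ for $0\le i\le L^2$. By \eqref{local}, the old kernel is at most $e^{O((\log t)^4)}$ times the new one. The tails $m_E,\hat m_E$ are $O((\log t)^4)$-balanced for the new rules. Each new rule depends only on the number $i_0\le(\log E)^2$ of prime factors of $n$ (or $n'$) up to $E$. For each choice of these two numbers and of $m/m_E$ and $\hat m/\hat m_E$, Lemma \ref{kernel} bounds the sum of the new kernel over balanced tails by $e^{O((\log t)^4)}(\log P)^{O(1)}$. The sum of $[m/m_E,\hat m/\hat m_E]^{-1}$ is at most $\prod_{p\le E}(1+3/p)$.

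By \eqref{crude} and \eqref{sparse}, the contribution of $P$ is therefore
\[
\ll e^{O((\log X)^4)}(\log P)^{O(1)}P^{-1/40}.
\]
Now sum over the powers of two $P\ge Y=\exp((\log X)^5)$.
\end{proof}

\begin{claim}\label{apart}
The tame regular close pairs with $X>t$ or $s<t$ contribute $O(\Psi)$.
\end{claim}

\begin{proof}[\textbf{Proof}]
First fix two hubs with $X>t$, so that $\Xi=X^{100}$. There are $O(X)$ values of $j$, and $\varpi\le t^9k/(\Xi UU'v_0v_0')$ by \eqref{Dsize}. The sum of $1/g$ over tame values of $g$ is $O(\log Z)$. So \eqref{k} and the bound $\sum_{r\le R}(N,r)\le R\,\tau(N)$ give
\[
\sum_{u,u',v_0,v_0'}\frac k{UU'v_0v_0'}\ll\tau(NN')^2(\log Z)^4 .
\]
By \eqref{crude}, Claim \ref{reg} and \eqref{Ksum}, the two hubs contribute $O(X^{-10})$. The total over all such hubs is $O(1)$.

Now let $X=t$ and $s\le t^{1/1000}$. Fix the hubs, $u'$, $v_0'$, and a dyadic range for $\rho'$. Let $\cV'$ be the set of $m'$ that occur. Write $q'=M\bar u/\bar v$ with $(\bar u,\bar v)=1$. Then $\bar v=\bar v_0m'$, where $\bar u\mid N'u'$ and $\bar v_0\mid Nv_0'$ are fixed. By Lemma \ref{prune}(a) and (f),
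\[
cD=\frac{\max(\psi v\bar u,\psi'\bar vu)}{(u,\bar u)(v_0,\bar v_0)},\qquad\text{so}\qquad\varpi\le\rho'\,s^5t^{-1/5}\,\frac{(u,\bar u)(v_0,\bar v_0)}{Uv_0}.
\]
The number $(u,\bar u)$ is within a factor $NN'$ of $g$. By tameness, either it or its cofactor in $\bar u$ is at most $Z^{101}$. So by Lemma \ref{prune}(d), our bound for $\varpi$ has sum $O(\rho't^{-1/6})$ over $u$ and $v_0$.

For each $(u,v_0)$, the kernel has sum $O(t^{11\kappa}(\nu(\cV')+t^{-10}))$, by \eqref{Ksum}. The sum of $\rho'(\nu(\cV')+t^{-10})$ over all the data fixed for $q'$ is $O(\Psi\log Y)$. There are $O(t^{1/500})$ choices for the hub of $q$. So level $t$ contributes $O(\Psi t^{-1/7})$.
\end{proof}

\begin{claim}\label{same}
The tame regular close pairs with $X=t=s$ contribute $O(\Psi^{3/2})$.
\end{claim}

\begin{proof}[\textbf{Proof}]
Here the two hubs lie in the same class, $m=n$, $m'=n'$, and $D\le T^{-5}$. If $c>1$, then $m,m'$ have the same least prime factor. Indeed, otherwise the proof of Claim \ref{reg} would give $W_p=0$ at the least prime of $mm'$, since $\eta_0=0$.

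Fix the class and $m,m'$. We will show that
\begin{equation}\label{base}
\sum\varpi\prod_{p\le Y}W_p(j)\ll\bigl(\Phi(m)\Phi(m')\bigr)^{1/2}.
\end{equation}
This suffices. By \eqref{crude}, Claim \ref{reg}, and Lemma \ref{kernel} with $\theta=1/3$, the class then contributes
\[
\ll\frac1\sigma\sum_{i\le i'}2^{(i+i')/2}\nu(\cV_i)^{1/3}\nu(\cV_{i'})^{2/3}\ll\frac1\sigma\sum_i2^i\nu(\cV_i).
\]
The last sum is at most a constant times the mass of the class, and $1/\sigma=\Psi^{1/2}$.

Let $\Lambda\ge1$ be the ratio of the larger to the smaller of $\rho h_0'$ and $\rho'h_0$. Then
\[
\varpi=\Bigl(\frac{\rho\rho'}{\Lambda h_0h_0'}\Bigr)^{1/2}.
\]
Put $\delta=T^{-1/2}$. Divide the pairs into \emph{boxes} according to the ranges $h_0\sim R$ and $h_0'\sim R'$, and according to which of the inequalities $\Lambda\le1/\delta$, $\rho\le T^{-5}$, $\rho'\le T^{-5}$ hold. If $RR'>1/\delta$, fix dyadic ranges for $\rho,\rho'$ as well. Let $\cR$ be the set of values of $(h_0,h_0')$ in a box.

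\emph{Step 1: if $\Lambda\le1/\delta$ on the box, then $|\cR|<\max(2,\delta RR')$.} Suppose not. Apply Lemma \ref{lattice} with $d=m/c$, $d'=m'/c$, and $D^*$ the largest value of $2D$ in the box. We obtain one pair $(\alpha,\alpha')$ that is exact throughout the box, with $b\ll T^{1/2}$ and
\[
m|\gamma-\alpha|\ll T\max\rho,\qquad m'|\gamma-\alpha'|\ll T\max\rho'.
\]
If $\rho\le T^{-5}$, this shows that $\alpha$ is the small-prime anchor of $q$. If $\rho>T^{-5}$, then $c>1$, so the least prime of $m$ divides $c$. That prime exceeds $Y$, and again $\alpha$ is the small-prime anchor. The same holds for $\alpha'$.

Let $p\le Y$. As the numerators have non-zero weight, the exponent of $p$ in the denominator of $(a+\alpha)/q$ is its exponent in $q$ plus its exponent in the denominator of $\alpha$. The same is true for $q'$. So exactness determines $\ord_p(h_0/h_0')$ in terms of $\alpha,\alpha'$.

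Suppose that a prime $p>Y$ divides $h_0$. Then $\ord_pu>\ord_pu'$ and $U>Y$. Also $\rho$ lies in a fixed dyadic range, so $v|\gamma-\alpha|\ll tT/U$. Thus $\alpha$ is the $u$-anchor, which contradicts (E2). By symmetry no such prime divides $h_0'$. Hence $|\cR|=1$, a contradiction.

\emph{Step 2: the boxes with $\Lambda\le1/\delta$ and $RR'\le1/\delta$.} By Step 1, $|\cR|\le1$, so $q$ and $q'$ determine each other within a box. Since $W_p\le1-1/p$ for the primes $p\le Y$ dividing $(q,q')$, we have $\prod_{p\le Y}W_p\ll(\pi\pi')^{1/2}(RR')^{1/6}$. By the Cauchy--Schwarz inequality, the box contributes $\ll(RR')^{-1/3}(\Phi(m)\Phi(m'))^{1/2}$ to \eqref{base}. This is summable over $R,R'$.

\emph{Step 3: the remaining boxes.} Subdivide them, if necessary, by dyadic ranges of $\rho,\rho'$. Let $\cA,\cA'$ be the sets of $q,q'$ in the class with the given $m,m'$ and these ranges. We show that the number of pairs in a box is
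\begin{equation}\label{count}
\ll t^{6\kappa}\bigl(|\cA||\cA'|\bigr)^{1/2}\bigl(|\cR|RR'\bigr)^{1/4}.
\end{equation}
By \eqref{k} we may write
\[
u=gd_1u_1,\qquad v_0'=g_0d_2v_1',\qquad u'=gd_3u_1',\qquad v_0=g_0d_4v_1,
\]
where $d_1d_2\mid N'$, $d_3d_4\mid N$ and $k=gg_0d_1d_2d_3d_4$. Put $\lambda=Md_1/d_4$ and $\lambda'=M'd_3/d_2$. Each of these takes at most $t^{402}$ values. If $\lambda/\lambda'=r/r'$ in lowest terms, then $r,r'\le t^{200}$, $h_0=ru_1v_1'$ and $h_0'=r'u_1'v_1$.

Fix $g,g_0$. Let $x(\lambda)$ and $x'(\lambda')$ count the $q$ and $q'$ that occur with labels $\lambda$ and $\lambda'$. Let $y(r/r')$ count the quadruples $(u_1,v_1,u_1',v_1')$ with $v_1,v_1'\le Z$ and $(ru_1v_1',r'u_1'v_1)\in\cR$. The labels and the quadruple determine the pair. So the number of pairs with given labels is at most $\min(xx',y)\le(xx'y)^{1/2}$. By Lemma \ref{hyper}, the total for this $(g,g_0)$ is $\ll t^\kappa(\sum x\sum x'\sum y)^{1/2}$. Here
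\[
\sum y\le\sum_{(h_0,h_0')\in\cR}\tau(h_0;Z)^2\tau(h_0';Z)^2\ll\bigl(|\cR|RR'\bigr)^{1/2}(\log t)^{O(1)}.
\]
By tameness and Lemma \ref{prune}(d), each $q$ occurs with $O(t^{4\kappa})$ values of $(g,g_0,d_1,d_4)$, and similarly for $q'$. The Cauchy--Schwarz inequality in $(g,g_0)$ now gives \eqref{count}.

In each of these boxes, either $\Lambda>1/\delta$ or, by Step 1, $|\cR|\ll\delta RR'$. So \eqref{count} bounds the sum of $\varpi$ over the box by
\[
\ll t^{6\kappa}\delta^{1/4}\Bigl(\sum_{\cA}\rho\sum_{\cA'}\rho'\Bigr)^{1/2}.
\]
For our pairs, $\rho'$ is within a factor $Z^{O(1)}$ of $\rho$, and each of $R,R'$ is within a factor $Z^{O(1)}$ of $1$ or of $1/\rho$. So each $\cA$ or $\cA'$ takes part in $(\log t)^{O(1)}$ boxes. Since $\pi\gg1/\log Y$ and $\delta^{1/4}=t^{-1/8000}$, one more application of the Cauchy--Schwarz inequality proves \eqref{base}.
\end{proof}

\section{Discussion of the error term}

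For $\gamma=0$, the error term in Theorem \ref{T1} is weaker than that of \cite{KMY}. Every part of our argument saves a power of $\Psi$ except the sieve estimate in Claim \ref{far}, which treats each pair separately and allows arbitrary residue classes. This suggests the following.

\begin{question}
Can the sets $I_q$ be chosen so that $\cN(x,Q)=2\Psi(Q)+O(\Psi(Q)^{1/2+\eps})$ for almost every $x$, whatever $\gamma$ and $\psi$ may be?
\end{question}

\end{document}
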